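\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\G}{\mathbb G_m}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sGW}{\mathcal{GW}}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\BG}{BG}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Wel}{Wel}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Spec}{Spec}
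\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\val}{val}

\begin{document}
\setcounter{tocdepth}{1}

\title{An algebraic quantum index and refined Welschinger invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic zero. We attach a quadratic form to a rational curve in a two-dimensional torus over $k$. Its determinant yields Levine's algebraic Welschinger mass, and for $k=\R$ its signature yields Mikhalkin's quantum index. We show that its exterior powers give invariant counts, with values in $\GW(k)$, of the rational curves tangent to the boundary of a toric surface at prescribed closed points, at least one of them rational. When all the points are rational we compute these counts: their generating function is the Block--G\"ottsche polynomial after a change of variable, multiplied by an explicit Pfister form.
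\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Welschinger \cite{W} found that the real rational curves through general points of a surface have an invariant count once each curve is given a sign. Levine \cite{L} replaced this sign by a rank one quadratic form $\Wel(C)$, built from the nodes of $C$, and obtained invariants in the Grothendieck--Witt ring $\GW(k)$. The theory was developed further by Kass, Levine, Solomon and Wickelgren \cite{KLSW}. It has been computed for many surfaces by Jaramillo Puentes and Pauli \cite{JP} and by Brugall\'e, Rau and Wickelgren \cite{BRW}.

The complex and the real count have a second common refinement: they are the values at $q=1$ and $q=-1$ of the polynomials of Block and G\"ottsche \cite{BG}, the tropical counterparts of the invariants of G\"ottsche and Shende \cite{GS}. For rational points on a toric del Pezzo surface, the quadratic count sees only these two values \cite{JP}. The whole polynomial can be read off from Gromov--Witten invariants of higher genus \cite{Bo}. Over $\R$ it also counts rational curves. Mikhalkin \cite{Mi} showed this for points on the toric boundary, by sorting the real curves according to the area enclosed by their logarithmic image, the \emph{quantum index}. Blomme \cite{Bl1,Bl2} extended the result to pairs of conjugate points and to higher dimension, and Itenberg and Shustin \cite{IS1,IS2} have treated further real situations. All these constructions rest on the topology of the real points.

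In this paper we construct the quantum index and the refined counts over any field of characteristic zero. We describe the result here for $\P^2$; the text treats every lattice polygon. Fix $d$ points on each coordinate line, $n=3d$ in all, subject to the Menelaus relation. The points may be permuted by the Galois group, but one of them is assumed rational. Following Mikhalkin, we count the rational curves of degree $2d$ tangent to the lines at these points. Each is a translate of the coordinatewise square of a rational curve $X$ of degree $d$, with $g=(d-1)(d-2)/2$ nodes. From the logarithmic Gauss map of $X$ we obtain a form $H$ of rank $n-2$. Adding a binary form for each node gives a form $Q$ of rank $n-2+2g$, the \emph{algebraic quantum index}. For $j\equiv n \bmod 2$ we set
\[
N_j=\sum_X\Tr_{k(X)/k}\bigl(\qf{\det H}\cdot\lambda^jQ\bigr)\in\GW(k),
\]
where $\lambda^j$ is the $j$th exterior power. For the top exterior power, the weight is exactly Levine's $\Wel(X)$.

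Our first main result is that every $N_j$ extends to a global section of the sheaf $\sGW$ on the space of reduced configurations (Theorem~\ref{thm:main}). It follows that $N_j$ depends only on the residue fields of the points and the square classes of their coordinates (Corollary~\ref{cor:inv}). The second main result (Theorem~\ref{thm:value}) is that, for rational points with coordinates $b=(b_1,\ldots,b_n)$,
\[
\sum_jN_j(b)\,z^j=\qf{2^{n-3}}\,\pi(b)\cdot z^{n-2}(1-z^2)^g\,\BG\Bigl(\frac{1+z}{1-z}\Bigr)
\quad\text{in }W(k)[z].
\]
Here $\BG$ is the Block--G\"ottsche polynomial for boundary conditions and $\pi(b)$ is an explicit Pfister form. So the exterior powers of one quadratic form lead from the complex count, at $j=n-2$, to the Welschinger count, at $j=n-2+2g$. For $d=3$ one has $\BG=q+7+q^{-1}$, hence $N_7=9\pi(b)$ and $N_9=-5\pi(b)$ in $W(k)$. For $k=\R$ and $b_i>0$, taking signatures gives Mikhalkin's formula.

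These results have definite limits. They concern genus zero and characteristic zero, and the closed formula is proved only for rational points. They also do not refine Levine's original count of curves through points in general position. For weights that depend only on the curve, this last restriction cannot be removed: we show in Theorem~\ref{thm:unique} that Levine's mass is, up to a constant factor, the only such weight giving an invariant count through general points of $\P^2$.

In \S\ref{sec:moduli} we set up the moduli space, and in \S\ref{sec:index} we define $H$ and $Q$. The main theorems are stated in \S\ref{sec:main}, where invariance is reduced, as in \cite{L}, to a study of divisors. This study occupies \S\ref{sec:irr} and \S\ref{sec:red}. Cusps, tacnodes and triple points are handled together by one application of duality. The delicate case is that of reducible curves: the individual weights do ramify there, and their residues cancel by a reciprocity law. We prove the closed formula in \S\ref{sec:trop} and the uniqueness of Levine's mass in \S\ref{sec:unique}.

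All fields have characteristic zero.

\section{Rational curves in a torus}\label{sec:moduli}

Let $T=\G^2$. For $m\in\Z^2$ we write $t\mapsto t^m$ for the corresponding cocharacter. We write $m\wedge m'$ for the determinant, and $\chi_m$ for the character with $\chi_m(t^{m'})=t^{m\wedge m'}$.

Fix a lattice polygon with $n$ lattice points on its boundary and $g$ in its interior, and let $S$ be its toric surface. Let $\Delta=(m_1,\ldots,m_n)$ be the primitive inner normals of the $n$ boundary segments. They span $\Q^2$ and have sum zero. For $B\subset\{1,\ldots,n\}$ put $m_B=\sum_{i\in B}m_i$. We choose the coordinates $(x,y)$ on $T$ so that every nonzero $m_B$ has nonzero first entry.

Let $M$ be the moduli space of smooth $n$-pointed genus zero curves $(C,t_1,\ldots,t_n)$ with a rational map $f$ to $T$ of the form
\[
f=c\cdot X^2,\qquad X(t)=\prod_i(t-t_i)^{m_i},\qquad c\in T.
\]
A factor with $t_i=\infty$ is omitted. We call the $t_i$ the \emph{ends}. The space $M$ is a $T$-torsor over $M_{0,n}$, of dimension $n-1$. At $t_i$ the map $f$ is tangent to the boundary of $S$, at the point with coordinate
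\begin{equation}\label{eq:b}
b_i=\chi_{m_i}(f)(t_i)=\chi_{m_i}(c)\prod_{j\ne i}(t_i-t_j)^{2m_i\wedge m_j}.
\end{equation}
Put $b_B=\prod_{i\in B}b_i$. The product of all the $b_i$ is $1$, which is the Menelaus relation. So we have a map
\[
\ev:M\to\B:=\{b\in\G^n\mid b_1\cdots b_n=1\}.
\]

Let $\B^0\subset\B$ be the open set where $b_i\neq b_j$ whenever $i\neq j$ and $m_i=m_j$. A superscript $0$ will denote the inverse image of $\B^0$. Let $\Sigma$ be the group of permutations preserving $\Delta$, and let $\Sigma_1\subset\Sigma$ be the stabilizer of $n$. These groups act freely on $\B^0$. Our configuration space is the smooth variety
\[
\Conf:=\B^0/\Sigma_1 .
\]

Consider the open subset of $\bar M_{0,n}$ of stable curves in which every node cuts off a set $B$ of ends with $m_B=0$. On such a curve the $\Z^2$-valued divisor $\sum 2m_it_i$ is principal. The choices of $f$ thus form a $T$-torsor $\tilde M\supset M$ over this open set. It is smooth, and $\ev$ extends to it.

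\begin{lemma}\label{lem:proper}
The map $\ev:\tilde M^0\to\B^0$ is proper.
\end{lemma}

\begin{proof}
Take a point of $M$ over a discretely valued field, such that $b$ extends to a point of $\B^0$ over the valuation ring. Let $\Gamma$ be the dual tree of the stable model, with a leg for each end. Send each vertex to the valuation of $f$ along the corresponding component. This extends to a piecewise affine map $h:\Gamma\to\R^2$, which has slope $2m_B$ on an edge or leg directed toward the set of ends $B$. On such an edge $m_B\wedge h$ is constant. On the $i$th leg it equals $\val(b_i)=0$, so by induction it vanishes on every edge. Hence each edge of nonzero slope lies on a line through the origin.

Suppose some vertex is not sent to $0$, and take one at maximal distance from $0$. Let $\Gamma_0$ be the largest subtree containing it whose edges have slope zero. At least three edges or legs leave $\Gamma_0$, and all are parallel to $h(\Gamma_0)$. Those pointing away from $0$ are legs with one and the same vector $m_i=u$. The reduction of $\chi_u(f)$ is constant on the components in $\Gamma_0$, so the $b_i$ of these legs have the same reduction. There is therefore at most one such leg. Since $u$ is primitive and the outgoing slopes sum to zero, at most one edge or leg points toward $0$. This is a contradiction.

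So $h$ vanishes at all vertices. Then all bounded edges have slope zero, and the point extends to $\tilde M$.
\end{proof}

Write $d\log X=\omega\,dt$, so that $\omega=(\omega_x,\omega_y)=\sum_im_i/(t-t_i)$.

\begin{lemma}\label{lem:generic}
A general point of $M$ has the following properties.\\[3pt]
i. The form $\omega_x\,dt$ has $n-2$ simple zeros, and $\omega_y\,dt$ vanishes at none of them.\\[3pt]
ii. If $a\ne a'$ are not ends and $X(a)=X(a')$, then $\omega(a)\wedge\omega(a')\neq0$.
\end{lemma}

\begin{proof}
Put $t_n=\infty$, and let $\alpha_i$ be the first entry of $m_i$. If (i) fails at $s$, the $n-1$ numbers $h_i=1/(s-t_i)$ satisfy either $\sum m_ih_i=0$ or $\sum\alpha_ih_i=\sum\alpha_ih_i^2=0$. Each condition has codimension two. Indeed, the nondegenerate form $\sum\alpha_ih_i^2$ can vanish on the hyperplane $\sum\alpha_ih_i=0$ only if $n=3$ and $\alpha_1+\alpha_2=0$, whereas $\alpha_3\ne0$. Letting $s$ vary, we see that (i) fails in codimension at least one.

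If (ii) fails at the general point, then by generic smoothness $a$ and $a'$ can be made to follow a first order motion of any $t_i$. Differentiate $X(a)=X(a')$ logarithmically and take the wedge product with $\omega(a)$. This gives
\[
\bigl(m_i\wedge\omega(a)\bigr)\Bigl(\frac1{a-t_i}-\frac1{a'-t_i}\Bigr)=0\qquad(i<n).
\]
Hence $\omega(a)=0$, contrary to (i).
\end{proof}

\section{The algebraic quantum index}\label{sec:index}

Take a point of $M/\Sigma$ over a field $F$, lying over $\B^0/\Sigma$ and satisfying (i) and (ii) of Lemma~\ref{lem:generic}. We call such a point \emph{ordinary}. Let $R\subset C$ be the zero scheme of $\omega_x\,dt$. Let $Z$ be the scheme of unordered pairs $\{a,a'\}$ with $a\ne a'$ and $X(a)=X(a')$. The curve $X(C)\subset S$ has arithmetic genus $g$, it is smooth along the boundary, and its singularities are ordinary multiple points. So $R$ and $Z$ are \'etale over $F$, of degrees $n-2$ and $g$.

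Suppose first that $C\cong\P^1_F$. Call a coordinate $t$ \emph{admissible} if it is finite on $R$ and on the pairs in $Z$. On $Z$ we then have the invertible functions
\[
\mathfrak d=(a-a')^2,\qquad \kappa=\frac{\omega(a)\wedge\omega(a')}{a-a'} .
\]
On $R$ we put $\kappa=\omega'\wedge\omega=\omega_x'\omega_y$, which is the limit of the same expression.

\begin{definition}
We set
\[
H=\Tr_{R/F}\qf{\kappa},\qquad Q=H+\Tr_{Z/F}\qf{2\kappa,-2\kappa\mathfrak d},
\]
and call $Q$ the \emph{algebraic quantum index}. The $j$th \emph{weight} is
\[
w_j=\qf{\det H}\cdot\lambda^jQ\in\GW(F).
\]
\end{definition}

Let $E$ be the scheme of ordered pairs over $Z$, together with the pairs $(a,a)$ for $a\in R$. Let $\sigma$ exchange the members of a pair. Then $Q$ is the form
\begin{equation}\label{eq:herm}
(\varphi,\psi)\mapsto\Tr_{E/F}(\kappa\cdot\varphi\cdot\sigma^*\psi)\quad\text{on }\sO(E).
\end{equation}

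\begin{lemma}\label{lem:cov}
A change of admissible coordinate by $\gamma\in\mathrm{GL}_2(F)$ multiplies $H$ and $Q$ by $\qf{\det\gamma}$. For $j\equiv n\bmod2$, the weight $w_j$ is independent of the coordinate. Its definition extends, compatibly with field extensions, to the case where $C$ is any conic.
\end{lemma}

\begin{proof}
Let $t=(\gamma_1u+\gamma_2)/\ell(u)$ with $\ell(u)=\gamma_3u+\gamma_4$. Passing from $t$ to $u$ multiplies $\kappa$ by $(\det\gamma)^3/(\ell(a)\ell(a'))^3$. By \eqref{eq:herm}, multiplication by $\ell(a)^3$ is a similitude from the old forms $H,Q$ to the new ones, with multiplier $(\det\gamma)^3$. These maps are compatible with composition in $\mathrm{GL}_2$.

For $j\equiv n$, divide the induced map on $\det H\otimes\Lambda^jQ$ by $(\det\gamma)^{3(n-2+j)/2}$. The result is an isometry, and it is the identity for scalar $\gamma$. So the form is independent of the coordinate up to canonical isometry, and Galois descent defines it for any conic.
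\end{proof}

We write $w^+=\sum_{j\equiv n}w_jz^j$ and $w^-=\sum_{j\not\equiv n}w_jz^j$, viewed in $W(F)[z]$. A change of coordinate multiplies $w^-$ by $\qf{\det\gamma}$, and it does the same to $dt$ modulo squares. Over each local ring of $C$, the curve $C$ has an admissible coordinate which is finite at the tautological point. Therefore
\begin{equation}\label{eq:G}
G=w^-\otimes dt
\end{equation}
is a well-defined polynomial in $z$ whose coefficients are everywhere unramified Witt classes on $C$, with values in $\Omega^1_C$. This holds for any conic $C$.

The next lemma does not require the point to lie in $M^0$. The Laplacian appearing in it is familiar from the Coulomb branch formula of \cite{MPS}, and the use of the Jacobian as a sign follows \cite{Bl2}.

\begin{lemma}\label{lem:jac}
Put $t_n=\infty$, and let $L$ be the form
\[
\sum_{i<j<n}\frac{m_i\wedge m_j}{t_j-t_i}\,(\xi_i-\xi_j)^2
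\]
on the $(n-1)$-tuples $\xi$ modulo constants. The Jacobian determinant of $\ev:M\to\B$ is a unit times $\det L$. At a point satisfying Lemma~\ref{lem:generic}(i) we have $H\cong L$. In particular $\ev$ is generically \'etale, and the generic point of $M$ is ordinary.
\end{lemma}

\begin{proof}
Rescaling $t$ moves $c$ along the kernel of $\chi_{m_n}$. So we obtain \'etale charts of $M$ by putting $t_1=0$ and confining $c$ to a coset of a subtorus complementary to this kernel. Then $b_n=\chi_{m_n}(c)$ is a coordinate on the coset. By \eqref{eq:b}, the matrix $(\partial\log b_i/\partial t_j)_{1<i,j<n}$ is $-2$ times that of $L$. This proves the first assertion.

Let $h_s$ be the vector with entries $1/(s-t_i)$. Expanding gives
\begin{equation}\label{eq:bez}
\frac{\omega(s)\wedge\omega(s')}{s-s'}
=\sum_{i<j<n}\frac{(m_i\wedge m_j)(t_j-t_i)}{(s-t_i)(s-t_j)(s'-t_i)(s'-t_j)}=L(h_s,h_{s'}).
\end{equation}
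So the $n-2$ vectors $h_s$, $s\in R$, are orthogonal, with nonzero values $\kappa(s)$. The map $\varphi\mapsto\Tr_{R/F}(\varphi(s)h_s)$ is thus an isometry from $H$ to $L$.
\end{proof}

\begin{remark}
The branches at a node of $X(C)$ are defined by adjoining $\sqrt{\mathfrak d}$, so the Hessian determinant at the node is $-\mathfrak d$ modulo squares. For nodal $X(C)$ the top weight is therefore
\[
w_{n-2+2g}=\qf{\det H\cdot\det Q}=\qf{\Nm_{Z/F}(-\mathfrak d)},
\]
which is the invariant $\Wel_F(X(C))$ of \cite[\S2]{L}.
\end{remark}

\begin{remark}
The definition of $Q$ is modelled on a formula of Mikhalkin \cite[Theorem 2]{Mi}. For a real curve with real ends, it expresses twice the quantum index as minus the degree of the logarithmic Gauss map, plus twice a signed count of the solitary nodes. By \eqref{eq:bez}, $H$ is the B\'ezout form of that Gauss map. The node term of $Q$ has signature $\pm2$ at a solitary node and $0$ at all other nodes. So, up to the choice of orientation, the signature of $Q$ is twice the quantum index. We make no use of this below.
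\end{remark}

\section{Curves and configurations}\label{sec:main}

A class in $\GW$ or $W$ of a discretely valued field is \emph{unramified} if its second residue vanishes. Exterior powers of unramified forms are unramified, and every class becomes unramified after an extension of even ramification index. We use three further standard facts.

\smallskip\noindent
\emph{Purity} \cite[Chapters 2 and 3]{Mo}. On a smooth integral $K$-scheme, the sections of $\sGW$ are the classes over the function field that are unramified in codimension one. On affine space every section comes from $\GW(K)$.

\smallskip\noindent
\emph{Duality} \cite{SS}. Let $\sO$ be a discrete valuation ring. Let $Y$ be finite and generically \'etale over $\sO$, and cut out by $r$ equations in a smooth $\sO$-scheme of relative dimension $r$, with Jacobian determinant $J$. Then $\Tr(\cdot/J)$ generates the $\sO$-dual of $\sO(Y)$. Hence $\Tr(\qf J\alpha)$ is unramified for every $\alpha\in W(Y)$.

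\smallskip\noindent
\emph{Reciprocity} \cite{GHKS}. Let $C$ be a smooth projective curve over $F$, and let $\alpha$ be a Witt class over $F(C)$ with values in $\Omega^1_C$. Then $\sum_{p\in C}\Tr_{F(p)/F}\partial_p\alpha=0$.

\begin{definition}
Let $j\equiv n\bmod 2$. Let $\mathfrak p$ be a point of $\Conf$ such that all points $\xi$ of $\tilde M^0/\Sigma_1$ above it are ordinary. We set
\[
N_j(\mathfrak p)=\sum_{\ev(\xi)=\mathfrak p}\Tr_{k(\xi)/k(\mathfrak p)}w_j(\xi)\in\GW(k(\mathfrak p)).
\]
We write $N_j$ for the value at the generic point.
\end{definition}

\begin{theorem}\label{thm:main}
For every $j\equiv n\bmod 2$, the class $N_j$ extends to a global section
\[
N_j\in H^0(\Conf,\sGW).
\]
Its value at $\mathfrak p$ is $N_j(\mathfrak p)$ for all $\mathfrak p$ in a dense open subset.
\end{theorem}

We give the proof now, assuming the results of the next two sections.

\begin{proof}
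By purity, we must show that $N_j$ is unramified at each codimension one point $\mathfrak p$ of $\Conf$. By Lemma~\ref{lem:proper}, the valuations above $\mathfrak p$ are given by prime divisors $D$ of $\tilde M^0/\Sigma_1$. After completing at $\mathfrak p$, the class $N_j$ is a sum of traces, one for each $D$. Such a trace is unramified by Proposition~\ref{prop:irr} if the general curve in $D$ is irreducible, and by Proposition~\ref{prop:red} otherwise.

Over a dense open subset of $\Conf$, the map $\ev$ and the schemes $R$ and $Z$ are finite \'etale, and $\kappa$ and $\mathfrak d$ are units. There the construction can be carried out in families, which gives the second assertion.
\end{proof}

From now on $N_j(\mathfrak p)$ denotes the value of this section at an arbitrary point. A $K$-point of $\Conf$ is given by an \'etale $K$-algebra $A$ of degree $n-1$, written as a product over the sides of the polygon, together with an element $b\in A^\times$. The remaining point has coordinate $\Nm_{A/K}(b)^{-1}$.

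\begin{corollary}\label{cor:inv}
Let $(A,b)$ and $(A,b')$ be $K$-points of $\Conf$. If $b'/b$ is a square in $A$, then $N_j(A,b)=N_j(A,b')$ in $\GW(K)$.
\end{corollary}

\begin{proof}
Let $\A(A)$ be the affine space over $K$ underlying $A$. Pull $N_j$ back along the dominant rational map $\A(A)\dashrightarrow\Conf_K$, $a\mapsto ba^2$. Over $\bar K$, this map is a morphism outside the divisors $a_i=0$ and the inverse images of the diagonals $b_i=b_l$, $m_i=m_l$.

By Lemma~\ref{lem:cov}, $N_j$ comes from the function field of $\B/\Sigma$. Each of the divisors above has even ramification index over this field. For $a_i=0$ this is due to the squaring, and a diagonal is fixed pointwise by a transposition in $\Sigma$. The pull-back is thus unramified on all of $\A(A)$, and so is constant.
\end{proof}

We recall the Block--G\"ottsche polynomial for boundary conditions \cite{BG,Mi}. Take general $\mu_1,\ldots,\mu_n\in\R$ with sum zero. Consider metric trees $\Gamma$ with $n$ labelled legs and a map $h:\Gamma\to\R^2$. We require $h$ to have slope $m_B$ on an edge or leg directed toward the set of legs $B$, and $m_i\wedge h=\mu_i$ on the $i$th leg. There are finitely many such tropical curves. Each is trivalent, and at each vertex $v$ the absolute value $e_v$ of the wedge product of two adjacent slopes is positive. One sets
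\[
\BG(q)=\sum_\Gamma\prod_v\frac{q^{e_v/2}-q^{-e_v/2}}{q^{1/2}-q^{-1/2}} .
\]
For $b\in\B(K)$ we define the Pfister form
\[
\pi(b)=\sum_B\qf{b_B},
\]
where $B$ runs over the subsets of $\{1,\ldots,n-1\}$ with $m_B\in2\Z^2$.

\begin{theorem}\label{thm:value}
For every field $K\supset k$ and every $b\in\B^0(K)$, we have
\[
\sum_{j\equiv n}N_j(b)\,z^j=\qf{2^{n-3}}\,\pi(b)\cdot z^{n-2}(1-z^2)^g\,\BG\Bigl(\frac{1+z}{1-z}\Bigr)
\]
in $W(K)[z]$. The rank of $N_j(b)$ is $2^{n-3}\binom{n-2+2g}{j}\BG(1)$.
\end{theorem}

These two statements determine $N_j(b)$ in $\GW(K)$. They are proved in \S\ref{sec:trop}.

\section{Irreducible curves}\label{sec:irr}

\begin{proposition}\label{prop:irr}
Let $D$ be a prime divisor of $M^0/\Sigma_1$ whose generic point lies over a codimension one point $\mathfrak p$ of $\Conf$. Then the contribution of $D$ to $N_j$ is unramified at $\mathfrak p$.
\end{proposition}

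\begin{proof}
Let $\sO$ be the complete local ring at the generic point of $D$, and choose a coordinate $t$ over $\sO$ with $t_n=\infty$. The maps $M^0\to M^0/\Sigma_1$ and $\B^0\to\Conf$ are \'etale. So by Lemma~\ref{lem:jac}, the valuation of $\det H$ has the same parity as that of the Jacobian of $\ev$. By duality, it suffices to show that $Q$ is unramified.

Write $X=(x(t),y(t))$. On the space of unordered pairs $\{a,a'\}$ of points other than ends, we use the coordinates $s=(a+a')/2$ and $\mathfrak d=(a-a')^2$. Put
\[
\varphi=\frac{x(a)-x(a')}{a-a'},\qquad\psi=\frac{y(a)-y(a')}{a-a'},
\]
and consider the $\sO$-schemes
\[
\mathcal Z=\{\varphi=\psi=0\}\ \subset\ \mathcal Z^+=\{\varphi=\mathfrak d\psi=0\}.
\]
On $\mathfrak d=0$ we have $\varphi=x'$ and $\psi=y'$. So the generic fibers are $Z$ and $Z\amalg R$.

Both schemes are finite over $\sO$. The zeros of $x'$ stay away from the ends, because $\omega_x\,dt$ has a nonzero integer residue at each end. Since $b\in\B^0(\sO)$, the map $X:C\to S$ is, in each fiber, an immersion at every end, and it sends no other point to the image of that end. Hence $\mathcal Z$ is closed in $\Sym^2C$. For the same reason $X$ is birational onto its image in each fiber, so $\mathcal Z$ has finite fibers.

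The function $\eta=\frac14(x(a)+x(a'))(y(a)+y(a'))$ equals $x(a)y(a)$ at every point of $\mathcal Z^+$, and so is a unit there. Let $J$ and $J^+$ be the Jacobians of $(\varphi,\psi)$ and $(\varphi,\mathfrak d\psi)$ with respect to $(s,\mathfrak d)$. On $Z$ we have
\[
\frac{\partial(\varphi,\psi)}{\partial(a,a')}=-\eta\,\frac{\omega(a)\wedge\omega(a')}{(a-a')^2},\qquad
\frac{\partial(s,\mathfrak d)}{\partial(a,a')}=-2(a-a').
\]
So $J=\eta\kappa/2\mathfrak d$ and $J^+=\eta\kappa/2$ on $Z$. On $R$ we have $J^+=x''y'=\eta\kappa$. Therefore
\[
Q=\Tr_{\mathcal Z^+}\qf{\eta J^+}-\Tr_{\mathcal Z}\qf{\eta J}
\]
in the Witt ring. Both terms are unramified by duality.
\end{proof}

\section{Reducible curves}\label{sec:red}

Let $D$ be a boundary divisor of $\tilde M^0/\Sigma_1$. Its generic curve is $C_1\cup C_2$, where $C_1$ carries $t_n$ and $C_2$ carries a set of ends $B$ with $m_B=0$. We use the subscripts $1$ and $2$ for the objects attached to the two components.

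It may happen that the vectors $m_i$ on a component are all parallel to one vector $u$. Then $\chi_u(f)$ is constant on that component. Since $b\in\B^0$, the component has just two ends, with opposite vectors, and $X$ embeds it as a translate of a subtorus. For such a component we put $H=Q=0$, so that $w^+=1$ and $w^-=0$. Any other component is a generic curve of its own degree, and so is ordinary.

Let $\sO$ be the complete local ring at the generic point of $D$. There are $s\in\sO$, a uniformizer $\epsilon$, and coordinates $t$ and $u$ with
\[
t_n=\infty,\qquad t=s+\epsilon u,
\]
which reduce to coordinates on $C_1$ and $C_2$ respectively. Let $u_i$, $i\in B$, be the $u$-coordinates of the ends in $B$, and put
\[
v_1=\sum_{i\notin B,\ i<n}\frac{m_i}{s-t_i},\qquad v_2=\sum_{i\in B}m_iu_i .
\]
These reduce to the values at the node of $d\log X_1/dt$ and $d\log X_2/d(-1/u)$. The node is a general point of each component, and $\Delta$ spans $\Q^2$. So $v_2\wedge v_1$ and the first entries of $v_1$ and $v_2$ are units.

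\begin{lemma}\label{lem:add}
1. $\tau:=b_B-1$ is congruent to $2\epsilon\,v_2\wedge v_1$ modulo $\epsilon^2$.\\[3pt]
2. For some $e\ge1$ we have
\[
H=H_1+\qf\epsilon H_2+\qf{1,-1},\qquad Q=Q_1+\qf\epsilon Q_2+e\qf{1,-1}.
\]
\end{lemma}

\begin{proof}
In the product of \eqref{eq:b} over $i\in B$, the factors involving $c$ cancel, as do those with $j\in B$. What remains is $\prod_{i\in B,\,j\notin B}(s+\epsilon u_i-t_j)^{2m_i\wedge m_j}$. This gives (1).

For (2), the points of $R_1,Z_1,R_2,Z_2$ lift uniquely by Hensel's lemma. The lifts contribute $H_1,Q_1$ and, by Lemma~\ref{lem:cov}, $\qf\epsilon H_2,\qf\epsilon Q_2$.

Two points of $R$ remain. Near the node $\omega$ has leading part $v_1+\epsilon v_2/(t-s)^2$, so to leading order these points are $t-s=\pm\theta$, where $\theta^2=-\epsilon v_{2x}/v_{1x}$. There $\omega_x'$ has leading term $\pm2v_{1x}/\theta$ and $\omega_y$ is a unit. Thus $\kappa$ is $\theta$ times a unit of $\sO$, modulo squares, and its trace form is hyperbolic.

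The map $X_1\cup X_2$ is an immersion, and it identifies no other point with the node or with an end. So each remaining pair in $Z$ specializes to a pair with one member on each component. The Galois group cannot exchange the two members, so $\mathfrak d$ is a square and the contribution is hyperbolic.
\end{proof}

\begin{proposition}\label{prop:red}
If the generic point of $D$ lies over a codimension one point $\mathfrak p$ of $\Conf$, then the contribution of $D$ to $N_j$ is unramified at $\mathfrak p$.
\end{proposition}

\begin{proof}
The point $\mathfrak p$ is the generic point of the image of the divisor $b_B=1$. This divisor determines $B$, because $n\notin B$. So $\tau$ is a uniformizer of the complete local ring at $\mathfrak p$. By Lemma~\ref{lem:add}(1), it is also a uniformizer of $\sO$.

Write $\lambda_z=\sum\lambda^jz^j$. In the Witt ring $\lambda_z\qf{1,-1}=1-z^2$, so Lemma~\ref{lem:add}(2) gives
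\[
w^+=-(1-z^2)^e\bigl(w_1^+w_2^++\qf\epsilon\,w_1^-w_2^-\bigr).
\]
The residue of the contribution of $D$ is therefore $-\qf2(1-z^2)^e$ times
\begin{equation}\label{eq:res}
\Tr_{k(D)/k(\mathfrak p)}\bigl(w_1^-w_2^-\qf{v_2\wedge v_1}\bigr).
\end{equation}
This is zero if one of the components has only two ends, so we assume that neither does.

Let $F$ be the field of definition of the pair of maps $(f_1,f_2)$, with the node forgotten. Then $k(\mathfrak p)\subset F\subset k(D)$. We regard $C_1,C_2$ as curves over $F$, and write $C_i^\circ$ for the complement of the ends. Since $D$ parametrizes two maps together with a point of intersection,
\[
I:=C_1^\circ\times_TC_2^\circ=\Spec k(D).
\]
We show that already the trace to $F$ in \eqref{eq:res} vanishes. The argument is an algebraic version of the fact that two loops in a quadrant of $\R^2$ have intersection number zero.

Write $f_i=(x_i,y_i)$. By our choice of coordinates on $T$, the maps $x_i:C_i^\circ\to\G$ are finite. Let $G_i$ be the class \eqref{eq:G} on $C_i$, and write $G_1=G_1^0\otimes d\log x_1$. Put
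\[
\mathcal E=F(C_1)\otimes_{F(x)}F(C_2),\qquad
\Theta=\Tr_{\mathcal E/F(C_2)}\bigl(G_1^0\cdot\qf{y_1/y_2-1}\bigr).
\]
We compute the residue of $G_2\Theta$ at each closed point $p$ of $C_2$.

Let $p\in C_2^\circ$. Over $\hat\sO_{C_2,p}$, the equation $x_1=x_2$ defines a finite subscheme of $C_1^\circ$, and $G_1^0$ is an unramified class multiplied by the Jacobian of this equation. By duality, the local factors on which $y_1/y_2-1$ is a unit contribute no residue. The other local factors correspond to the points of $I$ above $p$. They are \'etale over $\hat\sO_{C_2,p}$, since $v_{1x}\ne0$. On such a factor $y_1/y_2-1$ vanishes at the closed point, and its derivative with respect to $-1/u$ there is
\[
2\Bigl(\frac{v_{1y}v_{2x}}{v_{1x}}-v_{2y}\Bigr)=\frac{2\,v_2\wedge v_1}{v_{1x}} .
\]
At this point $G_1^0=\qf{2v_{1x}}w_1^-$. Also $G_2=w_2^-\otimes d(-1/u)$, because $u\mapsto-1/u$ has determinant one. So the points of $C_2^\circ$ contribute in total
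\[
\Tr_{I/F}\bigl(w_1^-w_2^-\qf{v_2\wedge v_1}\bigr).
\]

Now let $p$ be an end. The orders of $x_2$ and $y_2$ at $p$ are even. So there is a formal parameter $\varpi$ at $p$ such that $x_2$ is a monomial in $\varpi^2$, and $y_2=y_0\cdot(1+O(\varpi))$ for a monomial $y_0$ in $\varpi^2$. At no place of $\mathcal E$ above $p$ does $y_1/y_2$ take the value $1$. Otherwise $f_1$ and $f_2$ would pass through the same boundary point of $S$, contrary to $b\in\B^0$. It follows that $(y_1/y_2-1)/(y_1/y_0-1)$ takes the value $1$ at each such place, and so is a square in the completion. Thus, locally at $p$, the class $\Theta$ is defined over $F(p)((\varpi^2))$. It is therefore unramified at $p$, and so is $G_2\Theta$.

Reciprocity on $C_2$ now shows that \eqref{eq:res} vanishes.
\end{proof}

\section{Tropical curves}\label{sec:trop}

It suffices to prove Theorem~\ref{thm:value} at the generic point $\beta$ of $\B$. Put $F=k(\beta)$, $K=F((\tau))$ and $b_i=\beta_i\tau^{\mu_i}$, where the $\mu_i$ are general, sufficiently divisible even integers with sum zero. By Corollary~\ref{cor:inv}, $N_j(\beta)=N_j(b)$ in $\GW(K)$, and $\GW(F)\to\GW(K)$ is injective. The point $b$ also lies over the generic point of $\B$, so $N_j(b)$ is the sum of traces over $\ev^{-1}(b)$.

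For $a,a'\in\bar K^\times$ we write $a\approx a'$ if $|a/a'-1|<1$. Such a ratio is a square in any finite extension of $K$ containing it.

As in the proof of Lemma~\ref{lem:proper}, each point of $\ev^{-1}(b)$ gives, after rescaling the edges, one of the tropical curves $\Gamma$ in the definition of $\BG$. Put $t_n=\infty$, and root $\Gamma$ at the vertex on the $n$th leg. Each vertex $v$ has two sets of ends $P=P_v$ and $P'=P'_v$ below it, which we order so that $e_v=m_P\wedge m_{P'}$. Choose ends $t_P,t_{P'}$ from these sets and put $\delta_v=t_{P'}-t_P$. Then $t_j-t_i\approx\delta_v$ for all $i\in P$ and $j\in P'$. We scale $t$ so that $\delta_v=1$ at the root.

Making these replacements in \eqref{eq:b} gives a homomorphism of tori
\[
\Psi_\Gamma:T\times\G^{n-3}\to\B,\qquad(c,\delta)\mapsto b,
\]
in which the $\delta_v$ occur with even exponents. Under $\Psi_\Gamma$, the character $b_{P_v}$ pulls back to $\chi_{m_{P_v}}(c)\,\delta_v^{2e_v}$ times a monomial in the $\delta$ of the vertices above $v$. The $b_{P_v}$ and $b_n$ form a basis of the characters of $\B$. So $\Psi_\Gamma$ is an isogeny, with
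\begin{equation}\label{eq:deg}
\deg\Psi_\Gamma=2^{n-3}\prod_ve_v .
\end{equation}
The valuations of $c$ and of the $\delta_v$ are determined by $\Gamma$, and by divisibility of $\mu$ they are even integers. The map $\ev$ differs from $\Psi_\Gamma$ by factors which are regular functions of the ratios of consecutive $\delta_v$, equal to $1$ where these ratios vanish. By Hensel's lemma, taking leading coefficients identifies the part of $\ev^{-1}(b)$ belonging to $\Gamma$ with $\Psi_\Gamma^{-1}(\beta)\otimes_FK$.

The next proof locates nodes by means of roots of unity, as is usual in correspondence theorems \cite{Sh,JP}.

\begin{lemma}\label{lem:trop}
At a point of $\ev^{-1}(b)$ belonging to $\Gamma$ we have $H=\sum_v\qf{e_v\delta_v}$. In the Witt ring,
\[
Q=\sum_ve_v\qf{\delta_v}.
\]
\end{lemma}

\begin{proof}
Each $\bar K$-point $a$ of $C$, other than an end, retracts to a point of the metric tree $\Gamma$. This point is determined by the numbers $|a-t_i|$, so it is unchanged by the Galois group. If the members of a pair in $Z$ retract to different points, then $\mathfrak d$ is a square and the pair contributes a hyperbolic form. No pair retracts into the interior of a single leg: since $m_i$ is primitive, some character of $X$ is injective on the corresponding disc. It remains to treat vertices and bounded edges.

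We use the description \eqref{eq:herm}, in which factors of $\kappa$ of the form $\varphi\cdot\sigma^*\varphi$ may be dropped. For an \'etale scheme $Y$ with an involution $\sigma$, write $[Y]$ for the form $\Tr(\varphi\cdot\sigma^*\psi)$. If $Y$ is a diagonalizable group of order $r$ and $\sigma$ is inversion, the characters form an orthogonal basis, and $[Y]=r\qf r$.

\smallskip\noindent\emph{Vertices.}
On the component of $v$, the map $X$ reduces, up to translation, to the immersion $(t-t_P)^{m_P}(t-t_{P'})^{m_{P'}}$. By \eqref{eq:bez},
\[
\kappa\approx\frac{e_v\delta_v}{(a-t_P)(a-t_{P'})(a'-t_P)(a'-t_{P'})},
\]
which we may replace by $e_v\delta_v$. The component carries one point of $R$. There are $n-2$ vertices, so this accounts for all of $R$ and proves the formula for $H$.

Send an ordered pair $(a,a')$, $a\ne a'$, of the reduced map to
\[
(\zeta,\zeta')=\Bigl(\frac{a'-t_P}{a-t_P},\ \frac{a'-t_{P'}}{a-t_{P'}}\Bigr).
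\]
This identifies the set of such pairs with the group $\{\zeta^{m_P}\zeta'^{\,m_{P'}}=1\}$, of order $e_v$, with the three subgroups $\zeta=1$, $\zeta'=1$ and $\zeta=\zeta'$ removed. The involution $\sigma$ becomes inversion. The three subgroups meet pairwise in the identity. Their orders $r_1,r_2,r_3$ are the weights of the edges at $v$, the weight being the divisibility of the slope. All these pairs are transverse and so lift uniquely. Including the point of $R$, the vertex contributes
\begin{equation}\label{eq:vertex}
\qf{e_v\delta_v}\Bigl(1+e_v\qf{e_v}-\sum_{l=1}^3r_l\qf{r_l}+2\Bigr)
=e_v\qf{\delta_v}+\sum_{l=1}^3\bigl(\qf{e_v\delta_v}-r_l\qf{r_le_v\delta_v}\bigr).
\end{equation}

\smallskip\noindent\emph{Edges.}
Take a bounded edge, with lower vertex $v$ and upper vertex $v'$. Let $B$ be the set of ends below it, and write $m_B=ru$ with $u$ primitive. Translate $t$ so that one end in $B$ is $0$. On the annulus $|\delta_v|<|t|<|\delta_{v'}|$ we have
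\[
X=\text{const}\cdot t^{ru}\prod_{i\in B}(1-t_i/t)^{m_i}\prod_{j\notin B}(1-t/t_j)^{m_j}.
\]
Up to a constant, $\log\chi_u(X)$ is therefore $\alpha t+\gamma/t$ plus terms smaller than $\max(|\alpha t|,|\gamma/t|)$, where
\[
\alpha=-\sum_{j\notin B}\frac{u\wedge m_j}{t_j}\approx-\frac{e_{v'}}{r\delta_{v'}},\qquad
\gamma=-\sum_{i\in B}(u\wedge m_i)t_i\approx-\frac{e_v\delta_v}{r}.
\]
A complementary character of $X$ is a constant times the $r$th power of a coordinate $\tilde t\approx t$ on the annulus. So a pair in the annulus has $a'\approx\zeta a$ with $\zeta^r=1$ and $\zeta\ne1$. Equality of $\chi_u(X)$ at $a$ and $a'$ then forces $aa'\approx\rho:=\gamma/\alpha$.

The equations $a^r=a'^{\,r}$, $aa'=\rho$ are \'etale, so each of their solutions with $a\ne a'$ lifts uniquely. The scheme of ordered pairs is thus
\[
Y=\{a^{2r}=\rho^r\}\smallsetminus\{a^2=\rho\},\qquad\sigma(a)=\rho/a .
\]
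Using the powers of $a$ as bases, we find $[Y]=r\qf{2r,2r\rho}-\qf{2,2\rho}$. In a basis $u,u'$ with $u\wedge u'=1$, the vector $\omega$ has leading part $(r/t,\ \alpha-\gamma/t^2)$. Hence $\kappa\approx-2r\alpha/(aa')$. The edge therefore contributes
\begin{equation}\label{eq:edge}
\qf{-2r\alpha}[Y]=\bigl(r\qf{re_v\delta_v}-\qf{e_v\delta_v}\bigr)+\bigl(r\qf{re_{v'}\delta_{v'}}-\qf{e_{v'}\delta_{v'}}\bigr).
\end{equation}

The terms \eqref{eq:edge} cancel the terms of the last sum in \eqref{eq:vertex} that belong to bounded edges. The terms belonging to legs vanish, since legs have weight one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
The statement on ranks follows from \eqref{eq:deg}.

The algebra of $\Psi_\Gamma^{-1}(\beta)$ has a basis of monomials. A monomial has trace zero unless it is pulled back from $\B$, in which case its trace is $\deg\Psi_\Gamma$ times its value. So for a monomial $\chi$, the form $\Tr\qf\chi$ is a sum of hyperbolic planes and of one diagonal term for each basis monomial $\varphi$ such that $\varphi^2\chi$ is pulled back.

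If $\chi$ is a nonempty product of distinct $\delta_v$, with $v$ not the root, there is no such $\varphi$, because pulled back monomials have even exponents in the $\delta_v$. If $\chi=1$, the diagonal terms correspond to the characters of $\B$, modulo squares, that pull back to squares. These are the $b_B$ with $n\notin B$ and $m_B\in2\Z^2$. In the Witt ring we thus have
\begin{equation}\label{eq:traces}
\Tr\qf\chi=0\quad(\chi\neq1\text{ as above}),\qquad\Tr\qf1=\qf{\deg\Psi_\Gamma}\,\pi(\beta).
\end{equation}

Define $e$ by $2e+\sum e_v=n-2+2g$. By Lemma~\ref{lem:trop},
\[
w^++w^-=(1-z^2)^e\prod_v\qf{e_v\delta_v}\bigl(1+z\qf{\delta_v}\bigr)^{e_v}.
\]
Let $O_l(z)=\frac12\bigl((1+z)^l-(1-z)^l\bigr)\in\Z[z]$. By \eqref{eq:traces}, only the part $\qf{e_v}O_{e_v}(z)$ of the factor of a non-root vertex survives the trace. There are $n-3$ such vertices. Keeping only the powers $z^j$ with $j\equiv n$ then selects the part $\qf{e_v}O_{e_v}(z)$ at the root as well. With \eqref{eq:deg}, we find that $\Gamma$ contributes
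\[
\qf{2^{n-3}}\,\pi(\beta)\,(1-z^2)^e\prod_vO_{e_v}(z).
\]
For $q=(1+z)/(1-z)$ we have
\[
O_l(z)=z\,(1-z^2)^{(l-1)/2}\,\frac{q^{l/2}-q^{-l/2}}{q^{1/2}-q^{-1/2}} .
\]
Since $e+\sum_v(e_v-1)/2=g$, summing over $\Gamma$ gives the theorem.
\end{proof}

\section{Points in general position}\label{sec:unique}

We end by showing that the count through general points has no further weights of this kind. Let $d\ge3$ and $n=3d-1$. Let $V\subset M_{0,0}(\P^2,d)$ be the smooth variety of maps birational onto their image, and let $C$ be the generic curve, a conic over $k(V)$. Let $\ev:\bar M_{0,n}(\P^2,d)\to(\P^2)^n$ be the evaluation map.

We use the following facts from \cite[Lemma 1.2 and \S\S3--6]{L}; see also \cite{KLSW}. The map $\ev$ is \'etale at immersions of smooth curves. Let $D$ be a prime divisor of $V$, with inverse image $D_n$ in $M_{0,n}(\P^2,d)$. If the general curve of $D$ is cuspidal, then $\ev$ has ramification index two along $D_n$, and $\Wel$ has odd valuation along $D$. Otherwise $\ev$ is generically \'etale along $D_n$, and $\Wel$ has even valuation along $D$.

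\begin{theorem}\label{thm:unique}
Let $w\in W(k(V))$. Suppose that the trace of $w$ along $\ev$ is unramified at every codimension one point of $(\P^2)^n$. Then there is $c\in W(k)$ with $w=c\cdot\Wel$ in $W(k(V)(C))$. In particular, the resulting count is $c$ times Levine's.
\end{theorem}

\begin{proof}
Let $D\subset V$ be a prime divisor, so that $\dim D=n-1$. The closure $D'$ of $\ev(D_n)$ is a divisor. Its fiber over general points $p_1,\ldots,p_{n-1}$ is the union of the finitely many curves of $D$ through these points. So $D_n\to D'$ is birational.

Let $E$ be any prime divisor of $\bar M_{0,n}(\P^2,d)$ mapping onto $D'$. Its general point has $n$ distinct image points, so no marked component is contracted. If $E$ dominates $V$, then $\ev$ is \'etale and $w$ is unramified at the generic point of $E$. If not, $E$ is stable under moving the last marked point along its component. The image of this component then lies in a fiber of $D'$, so it is a curve of $D$, and $E$ is the closure of $D_n$. Hence only $D_n$ contributes to the residue along $D'$.

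By the facts recalled above, this residue is a rank one form times the residue of $w\cdot\Wel$ along $D_n$. In the cuspidal case this follows from the formulas $\Tr\qf{\sqrt\tau}=0$ and $\Tr\qf1=\qf{2,2\tau}$ for a ramified quadratic extension. So the residue of $w\cdot\Wel$ along $D$ vanishes in $W(k(D_n))$. It then vanishes over every extension of $k(D)$ which splits the conic, since $D_n$ becomes rational over such a field.

Let $Y$ be the affine space of triples of binary forms of degree $d$. The triples with a common factor have codimension two. Those defining an $l$-fold cover, $l\geq 2$, have dimension $3d/l+2l+1\le3d+1$, so they have codimension at least two. The remaining open set maps smoothly to $V$, and the universal conic is split over it. By the previous paragraph, the pull-back of $w\cdot\Wel$ is unramified on $Y$. It is therefore a constant $c\in W(k)$.

Finally, the generic fiber of $Y\dashrightarrow V$ is a $\G$-torsor over $\mathrm{Isom}(\P^1,C)$, and so becomes rational over $k(V)(C)$. Hence $w\cdot\Wel=c$ over that field.
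\end{proof}

\end{document}
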